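\documentclass[onecolumn,a4paper]{IEEEtran}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[noadjust]{cite}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\bH}{\mathbf{H}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Rx}{\mathsf{R}}
\newcommand{\Tx}{\mathsf{T}}
\newcommand{\snr}{\mathsf{snr}}
\newcommand{\DoF}{\mathsf{DoF}}
\newcommand{\dsym}{d_{\mathrm{sym}}}
\newcommand{\SD}{\mathrm{SD}}
\renewcommand{\le}{\leqslant}
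\renewcommand{\ge}{\geqslant}

\title{The Exact Condition for $K/2$ Degrees of Freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the constant $K$-user single-antenna interference channels in which each user can achieve $1/2$ degree of freedom (DoF). The criterion is algebraic and applies to every channel matrix, of every topology, with no exceptional set. When it fails, the loss in DoF equals, up to factors polynomial in $K$, the reciprocal of an arithmetic complexity of the channel matrix. The proof has two main ingredients. The first is a single-letter entropy formula for the DoF region, which we establish for all channel matrices. The second is a Pl\"unnecke-type entropy inequality for dilates by polynomials. As an application, we prove a conjecture of Tao on sum-difference exponents.
\end{abstract}

\section{INTRODUCTION}

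Interference alignment, introduced for the $K$-user interference channel (IC) by Cadambe and Jafar \cite{CJ08}, yields $K/2$ degrees of freedom (DoF) when the channel varies. Etkin and Ordentlich \cite{EO09} and Motahari et al.\ \cite{MGMK14} showed that constant channels can offer $K/2$ DoF as well, and that the arithmetic of the coefficients matters. Wu et al.\ \cite{WSV15} expressed the DoF through information dimension, under a condition on the cross gains that holds almost everywhere. Stotz and B\"olcskei \cite{SB16} used Hochman's theorem \cite{Hoc14} to turn this into a formula in Shannon entropies, again for almost all matrices. G\"ul, Stotz, Jafar, B\"olcskei, and Shamai \cite{GSJBS} then identified an injectivity condition for $1/2$ DoF per user, which is sufficient for all and necessary for almost all matrices. The present paper settles the question for every matrix and determines the order of the loss when $1/2$ DoF is out of reach.

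\textit{Relation to prior work.} A fully-connected IC has at most $K/2$ DoF \cite{HMN05}, and strictly fewer if $K\ge3$ and all coefficients are rational \cite{EO09}. Further strict bounds, for algebraic cross gains, appear in \cite{WSV15}. The injectivity condition of \cite{GSJBS} itself holds almost everywhere, so the matrices for which necessity is at issue form a null set. Necessity without exceptions is obtained in \cite{GSJBS} for $3$-user ICs that are not fully connected. The obstacle in general is the exceptional set of the DoF formula. We remove it by a passage from quantized to exact entropies for arbitrary real coefficients; for integer coefficients, a related passage is due to Makkuva and Wu \cite{MW18}. We follow \cite{GSJBS} in using polynomial codebooks and in balancing entropies before applying sumset inequalities. Our notion of complexity is Tao's \cite{Tao25}. A related dichotomy over finite fields was recently found by Sun \cite{Sun26} in distributed computation.

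\textit{Contributions.} We give a necessary and sufficient condition for $1/2$ DoF per user that is valid for all channel matrices, with upper and lower bounds of matching order on the loss when it fails. We prove the entropy formula for all matrices and for the whole DoF region. It follows that the condition of \cite{GSJBS} is necessary for every fully-connected IC and whenever $K\le4$, but not in general for $K\ge5$. The same tools determine the order of the sum-difference exponents for boundedly many slopes, as conjectured in \cite{Tao25}.

\textit{Notation.} Logarithms are to the base $2$, and \emph{discrete} means taking finitely many values. We write $H(\cdot)$, $h(\cdot)$, and $I(\cdot\,;\cdot)$ for entropy, differential entropy, and mutual information. For a random vector $U$ and $\delta>0$, we set $H_\delta(U):=H(\lfloor U/\delta\rfloor)$, with the floor taken entrywise. Sums and multiples of sets are formed elementwise. $\Q(\bg)$ is the field generated by the entries of $\bg$.

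\textit{Outline of the paper.} Section~\ref{sec:model} describes the model and Section~\ref{sec:main} states the main results. Section~\ref{sec:aux} contains auxiliary constructions, which are used in Section~\ref{sec:formula} to prove the DoF formula and in Section~\ref{sec:suff} to prove sufficiency. Section~\ref{sec:dilates} develops the entropy inequality behind the proof of necessity in Section~\ref{sec:nec}. Section~\ref{sec:cons} treats the injectivity condition and the full DoF region, and Section~\ref{sec:app} treats sum-difference exponents. Standard entropy estimates are collected in the appendices.

\section{SYSTEM MODEL}\label{sec:model}

Let $K\ge2$, and let $\bH=(h_{ij})\in\R^{K\times K}$ have nonzero diagonal entries and be known to all terminals. Receiver $i$ observes
\[
Y_i=\sqrt{\snr}\sum_{j=1}^K h_{ij}X_j+Z_i,\qquad i=1,\dots,K.
\]
As in \cite{GSJBS}, the noise is i.i.d.\ and absolutely continuous, with $h(Z_i)>-\infty$ and $H(\lfloor Z_i\rfloor)<\infty$. Messages are independent, and every codeword $x\in\R^n$ satisfies $\|x\|^2\le n$. We call $\bH$ \emph{fully connected} if it has no zero entry. A \emph{scaled version} of $\bH$ is a matrix $(a_ih_{ij}b_j)$ with nonzero reals $a_i,b_j$.

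The \emph{DoF region} $\cD(\bH)$ consists of all limits of vectors $(R_1,\dots,R_K)/(\frac12\log\snr)$, taken along sequences $\snr\to\infty$, with $(R_1,\dots,R_K)$ in the capacity region at $\snr$. With $\overline C$ denoting the sum-capacity, we set
\[
\DoF(\bH):=\limsup_{\snr\to\infty}\frac{\overline C(\bH;\snr)}{\frac12\log\snr},
\qquad
\dsym(\bH):=\sup\{d:(d,\dots,d)\in\cD(\bH)\}.
\]
\emph{Each user achieves $1/2$ DoF} if $(1/2,\dots,1/2)\in\cD(\bH)$.

\section{MAIN RESULTS}\label{sec:main}

The condition is formulated on the graph of the cross links.

\begin{definition}(Interference graph)
The graph $G(\bH)$ has vertices $\Rx_1,\dots,\Rx_K,\Tx_1,\dots,\Tx_K$, and an edge $\Rx_i\Tx_j$ whenever $i\ne j$ and $h_{ij}\ne0$. The \emph{gain} of a path or cycle is the product of a factor $h_{ij}$ for each step from $\Rx_i$ to $\Tx_j$ and a factor $h_{ij}^{-1}$ for each step from $\Tx_j$ to $\Rx_i$. For a connected component $C$, let $\F_C$ be the subfield of $\R$ generated by the gains of the cycles in $C$. User $i$ is \emph{looped} if $\Rx_i$ and $\Tx_i$ lie in the same component. In this case $C(i)$ denotes that component and $\pi_i$ the gain of a path from $\Rx_i$ to $\Tx_i$.
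\end{definition}

Our condition is
\begin{equation}\tag{F}\label{F}
h_{ii}/\pi_i\notin\F_{C(i)}\quad\text{for every looped user } i.
\end{equation}
It does not depend on the choice of the paths and is invariant under scaling. The next two definitions quantify its failure.

\begin{definition}(Complexity \cite{Tao25})
Let $\bg=(g_1,\dots,g_k)$, $k\ge0$, be a list of nonzero reals and let $s\in\R$. Then $\chi(s;\bg)$ is the least integer $D\ge1$ such that $s=P(\bg)/Q(\bg)$, with $Q(\bg)\ne0$, for integer polynomials $P,Q$ of total degree at most $D$ whose coefficients have modulus at most $2^D$. If $s\notin\Q(\bg)$, then $\chi(s;\bg):=\infty$.
\end{definition}

\begin{definition}(Normalized matrices)
$\bH$ is \emph{normalized} if every component $C$ of $G(\bH)$ has a spanning tree on whose edges $h_{ij}=1$. For such $\bH$, let $\bg_C$ list the entries on all edges of $C$, and set
\[
\chi(\bH):=\min_{i\text{ looped}}\chi(h_{ii};\bg_{C(i)}),\qquad\min\emptyset:=\infty.
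\]
\end{definition}

Every matrix has a normalized scaled version, obtained by choosing the row and column factors one at a time along the trees. For normalized $\bH$ we may take $\pi_i=1$, and $\F_C=\Q(\bg_C)$. Thus \eqref{F} is equivalent to $\chi(\bH)=\infty$.

\begin{theorem}\label{thm:main}
For every channel matrix $\bH$, each user achieves $1/2$ DoF if and only if \eqref{F} holds. Moreover, let $\chi\in\{1,2,\dots,\infty\}$ be the complexity of any normalized scaled version of $\bH$. If $\bH$ is not diagonal, then
\begin{equation}\label{eq:gap}
\frac{2^{-15}}{K^5\chi}\ \le\ \frac12-\dsym(\bH)\ \le\ \frac{K^4}{\chi}.
\end{equation}
If $\bH$ is fully connected and $K\ge3$, then also
\begin{equation}\label{eq:gapsum}
\frac{2^{-15}}{K^5\chi}\ \le\ \frac K2-\DoF(\bH)\ \le\ \frac{K^5}{\chi}.
\end{equation}

\textit{Proof.} See Sections~\ref{sec:suff} and~\ref{sec:nec}.
\end{theorem}

\begin{remark}
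A fully-connected $3$-user IC can be scaled to
\[
\begin{pmatrix}s_1&1&1\\1&s_2&1\\1&g&s_3\end{pmatrix}.
\]
It has $3/2$ DoF precisely when none of $s_1,s_2,s_3$ lies in $\Q(g)$, whatever the real number $g\neq0$ may be.
\end{remark}

\begin{remark}
The bounds match for each fixed $K$, uniformly over all matrices. We make no claim that the powers of $K$ are optimal.
\end{remark}

For independent discrete real random variables $V_1,\dots,V_K$, write
\[
A_i:=H\Big(\sum_{j}h_{ij}V_j\Big),\qquad B_i:=H\Big(\sum_{j\ne i}h_{ij}V_j\Big).
\]
Let $\cE(\bH)$ be the closure of the set of $(d_1,\dots,d_K)\in[0,\infty)^K$ for which there are such $V_j$ and an $L>0$ with
\begin{equation}\label{eq:E}
A_i\le L\quad\text{and}\quad Ld_i\le A_i-B_i,\qquad i=1,\dots,K.
\end{equation}

\begin{theorem}\label{thm:formula}
For every channel matrix $\bH$, we have $\cD(\bH)=\cE(\bH)$. Each point of this set is attained as a limit over all $\snr\to\infty$, not only along a sequence. In particular, the $\limsup$ defining $\DoF(\bH)$ is a limit, and
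\begin{equation}\label{eq:sumformula}
\DoF(\bH)=\sup_{V_1,\dots,V_K}\frac{\sum_i(A_i-B_i)}{\max_iA_i},
\end{equation}
where the $V_j$ are not all deterministic.

\textit{Proof.} See Section~\ref{sec:formula}.
\end{theorem}

\begin{remark}\label{rem:vector}
The set $\cE(\bH)$ is unchanged if the $V_j$ may take values in $\R^n$, because some linear functional is injective on the finitely many values of the $2K$ sums involved. It is also invariant under scaling, as one sees by replacing $V_j$ with $V_j/b_j$. Time sharing shows that $\cD(\bH)$ is convex.
\end{remark}

\begin{remark}
An $\F$-linear functional, with $\F=\Q(\bH)$, shows in the same way that the $V_j$ may be taken in $\F$. Hence $\cD(\sigma(\bH))=\cD(\bH)$ for every field embedding $\sigma:\F\to\R$. The DoF region therefore depends only on the polynomial relations among the coefficients, and not on how well they can be approximated by rationals.
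\end{remark}

\begin{remark}
By the proof of \cite[Prop.~1]{SB16}, the information-dimension expression of \cite{WSV15} always lies between the two sides of \eqref{eq:sumformula}. So the formula of \cite{WSV15}, too, holds for all $\bH$.
\end{remark}

\section{PROOF IDEA AND AUXILIARY RESULTS}\label{sec:aux}

A receiver sees linear combinations of the inputs only up to resolution $\delta=\snr^{-1/2}$, whereas \eqref{eq:E} involves exact entropies. Rounding the inputs to the grid $\delta\mathbb Z$ does not close this gap, since a combination with irrational coefficients can reveal all the rounded inputs. We round instead to a $\delta$-dense set whose linear combinations have few points in each interval of length $\delta$. This set is built from random dilates of a polynomial codebook, so no Diophantine property of $\bH$ is needed.

We start with the codebooks. The following is a quantitative form of \cite[Lem.~1]{GSJBS}; similar sets are used in \cite{Tao25}.

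\begin{lemma}\label{lem:growth}
Let $\bg$ be a list of $k\ge0$ nonzero reals, and let $b\ge2$ and $n\ge1$ be integers. There are finite sets $\{0,1\}\subseteq\cW\subseteq\cW^+\subseteq\R$ such that
\begin{enumerate}
\item[(a)] $\log|\cW^+|\le2^{(k+1)/n}\log|\cW|$;
\item[(b)] $a_1\cW+\dots+a_b\cW\subseteq\cW^+$ for all $a_1,\dots,a_b\in\{0,1,g_1,\dots,g_k\}$;
\item[(c)] if $\chi(s;\bg)>2n\max\{k,b\}$, then $(w,w')\mapsto w+sw'$ is injective on $\cW^+\times\cW^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cW_m$ be the set of values at $\bg$ of the polynomials of degree less than $m$ in each variable with coefficients in $\{0,\dots,b^m-1\}$. Splitting each exponent range, and the base-$b$ digits of each coefficient, into two halves gives
\[
\cW_{2n}\subseteq\sum_{e\in\{0,1\}^{k+1}}\big(b^{e_0}g_1^{e_1}\cdots g_k^{e_k}\big)^n\,\cW_n .
\]
Hence $\log|\cW_{2n}|\le2^{k+1}\log|\cW_n|$, and some $m\in\{n,\dots,2n-1\}$ satisfies $\log|\cW_{m+1}|\le2^{(k+1)/n}\log|\cW_m|$. Take $\cW=\cW_m$ and $\cW^+=\cW_{m+1}$. Then (a) holds, and (b) follows from $b(b^m-1)<b^{m+1}$. If $w+sw'=u+su'$ for distinct pairs, then $w'\ne u'$ and $s=(u-w)/(w'-u')$. Numerator and denominator are values of polynomials of total degree at most $2nk$ with coefficients of modulus at most $b^{2n}\le2^{2nb}$. This proves (c).
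\end{proof}

The next lemma is a standard random projection estimate. It replaces the use of Hochman's theorem in \cite{SB16,GSJBS}.

\begin{lemma}\label{lem:proj}
Let $U$ be a discrete real random variable and $U^m$ a vector of $m$ independent copies of $U$. There is a constant $c_U$ such that, for all $m\ge1$ and $0<\delta\le2^{-mH(U)}$,
\[
\int_{[0,1]^m}\big(mH(U)-H_\delta(\tau\cdot U^m)\big)\,\mathrm d\tau\le c_U\sqrt m .
\]
The integrand is nonnegative.
\end{lemma}

\begin{proof}
We may assume that $U$ is not deterministic. Let $\beta$ be the least distance between two of its values, and let $p$ be the mass function of $U^m$. Put $q_\tau(u):=\Pr(\lfloor\tau\cdot U^m/\delta\rfloor=\lfloor\tau\cdot u/\delta\rfloor)$. The integrand equals $\mathbb E\log(q_\tau(U^m)/p(U^m))\ge0$. Distinct values $u,u'$ of $U^m$ differ by at least $\beta$ in some coordinate, so $\{\tau:|\tau\cdot(u-u')|<\delta\}$ has measure at most $2\delta/\beta$. Thus $\int q_\tau(u)\,\mathrm d\tau\le p(u)+2\delta/\beta$. By Jensen's inequality, the integral in the lemma is at most
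\[
\mathbb E\log\Big(1+\frac{2\delta}{\beta\,p(U^m)}\Big)\le\log\Big(1+\frac2\beta\Big)+\mathbb E\Big|\log\frac1{p(U^m)}-mH(U)\Big|.
\]
The last term is $O(\sqrt m)$, as it is the mean modulus of a centered sum of $m$ i.i.d.\ bounded variables.
\end{proof}

We can now construct the quantizer.

\begin{lemma}\label{lem:quant}
Fix $\bH$ and $\varepsilon>0$. For all sufficiently small $\delta>0$ there is a finite set $\Lambda\subseteq\R$ containing $0$ such that
\begin{enumerate}
\item[(a)] every point of $[0,1]$ is within distance $\delta$ of $\Lambda$;
\item[(b)] for each $i$, every interval of length $\delta$ contains at most $\delta^{-\varepsilon}$ points of $\sum_jh_{ij}\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:growth} to the nonzero entries of $\bH$, with $b=K+1$ and $n$ large. This gives sets with
\[
\cW+\sum_jh_{ij}\cW\subseteq\cW^+\quad\text{for all }i,\qquad|\cW^+|\le|\cW|^{1+\varepsilon/2}.
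\]
These sets stay fixed, and $o(1)$ refers to $\delta\to0$. Let $m=\lfloor\log(1/\delta)/\log|\cW|\rfloor$. By Lemma~\ref{lem:proj}, with $U$ uniform on $\cW$, there is a $\tau\in[0,1]^m$ such that $\Lambda_0:=\tau_1\cW+\dots+\tau_m\cW$ satisfies
\[
|\cA|\ge|\cW|^m2^{-O(\sqrt m)}=\delta^{-1+o(1)},\qquad\text{where }\cA:=\{\lfloor x/\delta\rfloor:x\in\Lambda_0\}.
\]
We have $\cA\subseteq[-M,M]$ for $M:=\lceil m\max_{w\in\cW}|w|/\delta\rceil=\delta^{-1-o(1)}$, and $M\ge1/\delta$.

If $t$ is a uniformly random integer in $[-2M,2M]$, a given integer in $[0,M]$ belongs to $\cA+t$ with probability $\rho:=|\cA|/(4M+1)\ge\delta^{o(1)}$. By the union bound, $\lceil\rho^{-1}\ln(2M+2)\rceil$ independent shifts cover all integers in $[0,M]$ with positive probability. So there is a set $\cT\subseteq\mathbb Z$ with $0\in\cT$ and $|\cT|\le\delta^{-o(1)}$ such that $\cA+\cT\supseteq\{0,\dots,M\}$. The set $\Lambda:=\Lambda_0+\delta\cT$ meets every cell $[a\delta,(a+1)\delta)$ with $0\le a\le M$, which proves (a).

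For (b), observe that
\[
\Big|\Lambda+\sum_jh_{ij}\Lambda\Big|\le|\cW^+|^m\,|\cT|^{K+1}\le\delta^{-1-\varepsilon/2-o(1)}.
\]
Suppose that an interval of length $\delta$ contains $\nu$ points of $\sum_jh_{ij}\Lambda$. Choosing a point of $\Lambda$ in every third cell gives at least $1/(3\delta)$ points at mutual distance greater than $2\delta$. The translates of the $\nu$ points by these are disjoint. Therefore $\nu/(3\delta)\le\delta^{-1-\varepsilon/2-o(1)}$, and $\nu\le\delta^{-\varepsilon}$ for small $\delta$.
\end{proof}

\section{PROOF OF THEOREM~\ref{thm:formula}}\label{sec:formula}

\textit{Achievability.} Let $V_1,\dots,V_K$ and $L$ satisfy \eqref{eq:E}. Put $U_i=\sum_jh_{ij}V_j$, and let $v\ge1$ bound all $|V_j|$. For large $\snr$, let $m$ be the largest integer with $mv2^{mL}\le\sqrt{\snr}$, and let $\delta=mv/\sqrt{\snr}$. Then $\delta\le2^{-mA_i}$ for all $i$, and $\frac12\log\snr=mL+O(\log m)$. Summing Lemma~\ref{lem:proj} over $i$ gives a single $\tau\in[0,1]^m$ with
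\[
H_\delta(\tau\cdot U_i^m)\ge mA_i-O(\sqrt m),\qquad i=1,\dots,K.
\]
Use the independent inputs $X_j=\tau\cdot V_j^m/(mv)$. They satisfy $|X_j|\le1$ and give $Y_i=\tau\cdot U_i^m/\delta+Z_i$. The interference at receiver $i$ has entropy at most $mB_i$. Hence, by \eqref{eq:A1},
\[
I(X_i;Y_i)=I(X_1,\dots,X_K;Y_i)-I(X_1,\dots,X_K;Y_i\,|\,X_i)\ge m(A_i-B_i)-O(\sqrt m).
\]
These rates are achieved simultaneously by random coding, with interference treated as noise. So $(d_1,\dots,d_K)$ is attained as a limit over all $\snr\to\infty$. The set of points attained in this way is closed, and hence contains $\cE(\bH)$.

\textit{Converse.} Fix $\varepsilon>0$, let $\delta=\snr^{-1/2}$ be small, and take $\Lambda$ from Lemma~\ref{lem:quant}. Below, $c$ denotes constants depending only on $\bH$ and the noise distribution. Let $(R_1,\dots,R_K)$ be achievable. Consider a code of large block length $n$, and let $X_j\in\R^n$ be the random codeword of user $j$. Write $S_i=\sum_jh_{ij}X_j$ and $S_i'=\sum_{j\ne i}h_{ij}X_j$. Fano's inequality and \eqref{eq:A1} give
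\begin{equation}\label{eq:fano}
nR_i\le I(X_i;Y_i)+n\le H_\delta(S_i)-H_\delta(S_i')+cn .
\end{equation}
Choose $q:[0,1)\to\Lambda$ with $|q(x)-x|\le\delta$, and define, entrywise,
\[
V_j:=\lfloor X_j\rfloor+q(X_j-\lfloor X_j\rfloor).
\]
The $V_j$ are independent and discrete. Let $S$ be $S_i$ or $S_i'$, and let $T$ be the same combination of the $V_j$. Since $\|T-S\|_\infty\le c\delta$, \eqref{eq:A2} gives $|H_\delta(T)-H_\delta(S)|\le cn$.

Given $\lfloor X_1\rfloor,\dots,\lfloor X_K\rfloor$ and $\lfloor T/\delta\rfloor$, each entry of $T$ lies in a known translate of $\sum_jh_{ij}\Lambda$ (recall that $0\in\Lambda$) and in a known interval of length $\delta$. It therefore has at most $\delta^{-\varepsilon}$ possible values. Also $H(\lfloor X_j\rfloor)\le cn$ by \eqref{eq:A3}. It follows that
\begin{equation}\label{eq:transfer}
H_\delta(S)-cn\le H(T)\le H_\delta(S)+n\varepsilon\log(1/\delta)+cn .
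\end{equation}
By \eqref{eq:fano}, \eqref{eq:transfer}, and \eqref{eq:A3}, the entropies associated with the $V_j$ satisfy
\[
A_i\le n\big((1+\varepsilon)\log(1/\delta)+c\big),\qquad A_i-B_i\ge n\big(R_i-\varepsilon\log(1/\delta)-c\big).
\]
By Remark~\ref{rem:vector}, the vector with entries
\[
\frac{\max\{R_i-\varepsilon\log(1/\delta)-c,\,0\}}{(1+\varepsilon)\log(1/\delta)+c}
\]
belongs to $\cE(\bH)$. As $\log(1/\delta)=\frac12\log\snr$, letting $\snr\to\infty$ and then $\varepsilon\to0$ proves $\cD(\bH)\subseteq\cE(\bH)$. Maximizing $\sum_id_i$ over this compact set gives \eqref{eq:sumformula}.\hfill$\square$

\section{PROOF OF SUFFICIENCY IN THEOREM~\ref{thm:main}}\label{sec:suff}

We prove the upper bound in \eqref{eq:gap}. The argument also covers diagonal $\bH$, and for $\chi=\infty$ it shows that \eqref{F} is sufficient. By Remark~\ref{rem:vector} we may assume that $\bH$ is normalized. If $\chi\le2K^2$, the bound is trivial. Otherwise, let $n\ge1$ satisfy $2K^2n<\chi$, and put $\theta=2^{K^2/n}$.

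For each component $C$, apply Lemma~\ref{lem:growth} to $\bg_C$ with $b=K$ to obtain $\cW_C$ and $\cW_C^+$. Note that $\bg_C$ has at most $K(K-1)$ entries. For large $\nu$, let $M_C=\lfloor\nu/\log|\cW_C|\rfloor$, and give each component its own block of coordinates in $\bigoplus_C\R^{M_C}$. If $\Tx_j\in C$, let $V_j$ be uniform on $\cW_C^{M_C}$ in block $C$ and zero elsewhere. Take the $V_j$ independent. Then $\nu-O(1)\le H(V_j)\le\nu$ as $\nu\to\infty$.

Let $C$ be the component of $\Rx_i$. By Lemma~\ref{lem:growth}(b), the interference at receiver $i$ lies in $(\cW_C^+)^{M_C}$, inside block $C$. So $B_i\le\theta\nu$ by Lemma~\ref{lem:growth}(a). If user $i$ is not looped, its signal occupies a different block. If it is looped, Lemma~\ref{lem:growth}(c) applies to $s=h_{ii}$ in every coordinate. In both cases the received sum determines signal and interference, so that $A_i=H(V_i)+B_i\le(1+\theta)\nu$. Theorem~\ref{thm:formula}, with $L=(1+\theta)\nu$ and $\nu\to\infty$, yields
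\[
\frac12-\dsym(\bH)\le\frac12-\frac1{1+\theta}=\frac12\tanh\Big(\frac{K^2\ln2}{2n}\Big)\le\frac{K^2}{4n}.
\]
If $\chi=\infty$, let $n\to\infty$. Otherwise the largest admissible $n$ is at least $\chi/(4K^2)$, and the bound follows.\hfill$\square$

\section{ENTROPY OF POLYNOMIAL DILATES}\label{sec:dilates}

The Ruzsa distance of discrete real random variables $X,Y$ is
\[
\Delta(X,Y):=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),
\]
where $X',Y'$ are independent copies of $X,Y$. Its basic properties are listed in Appendix~B. The proof of necessity rests on the following inequality.

\begin{proposition}\label{prop:dilate}
Let $X$ be a discrete real random variable and $\bg$ a list of $k$ nonzero reals. If $\Delta(X,aX)\le\kappa$ for all $a\in\{1,g_1,\dots,g_k\}$, then every nonzero $s\in\Q(\bg)$ satisfies
\[
\Delta(X,sX)\le120\,(k+2)^2\,\chi(s;\bg)\,\kappa .
\]
\end{proposition}

Adding monomials one at a time gives a bound of order $\chi(s;\bg)^{k+1}\kappa$ \cite[Sec.~2]{Tao25}. To get linear growth, we first condition $X$ on suitable side information. The argument adapts Petridis's proof of Pl\"unnecke's inequality \cite{Pet12}, with a penalized minimization in the spirit of \cite{GGMT25}. For a recent entropic approach to Pl\"unnecke's inequality for sets, see \cite{NNZ26}.

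Let $U$ be a discrete random variable defined jointly with $X$. For a nonempty finite multiset $\cA$ of nonzero reals, put
\[
f_U(\cA):=H\Big(\sum_{a\in\cA}aX_a\;\Big|\;(U_a)_{a\in\cA}\Big),
\]
where the $(X_a,U_a)$ are independent copies of $(X,U)$, one for each element counted with multiplicity. Unions and products of multisets are also taken with multiplicity. Note that $f_U$ is monotone under inclusion, that $f_U(a\cA)=f_U(\cA)$ for $a\ne0$, and that $f_U(\{1\})=H(X|U)$.

\begin{lemma}\label{lem:plun}
Let $\cS$ be a finite multiset of nonzero reals containing $1$, and suppose that $H(\sum_{a\in\cS}aX_a)-H(X)\le\kappa_0$. For every integer $N\ge1$ and every $\eta>0$ there is a discrete $U$ with
\[
I(X;U)\le N\kappa_0\qquad\text{and}\qquad f_U(\cS^N)-H(X|U)\le2N\kappa_0+\eta .
\]
\end{lemma}

\begin{proof}
Let $\lambda=1+1/N$ and $\Phi(U):=f_U(\cS)-\lambda H(X|U)$. This functional is bounded below. Given $\eta'>0$, choose $U$ such that $\Phi(U)$ is within $\eta'$ of the infimum and does not exceed the value of $\Phi$ at a constant. Write $f=f_U$ and $e_n=f(\cS^n)-H(X|U)\ge0$. The comparison with a constant reads $e_1+I(X;U)/N\le\kappa_0$. Hence $I(X;U)\le N\kappa_0$ and $e_1\le\kappa_0$.

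We claim that, for every nonempty $\cA$ and every $u\ne0$,
\begin{equation}\label{eq:step}
f\big(\cS(\cA\cup\{u\})\big)-f(\cS\cA)\le\lambda\big(f(\cA\cup\{u\})-f(\cA)\big)+\eta'.
\end{equation}
After dividing $\cA\cup\{u\}$ by $u$, we may take $u=1$. Let $Z=\sum_{a\in\cA}aX_a$ and $U'=(U_a)_{a\in\cA}$, with $(Z,U')$ independent of $(X,U)$. Set $U^*=(U,U',X+Z)$. Then
\begin{equation}\label{eq:step1}
f(\cA\cup\{1\})-f(\cA)=I(X;X+Z\,|\,U,U')=H(X|U)-H(X|U^*).
\end{equation}
Now take independent copies $(X_v,U_v,Z_v,U'_v)$, $v\in\cS$, of $(X,U,Z,U')$. Put $\bar X=\sum_vvX_v$, $\bar Z=\sum_vvZ_v$, and $\bar U=(U_v,U'_v)_v$. Since $\bar X+\bar Z$ is a function of $(X_v+Z_v)_v$,
\begin{align}
f\big(\cS(\cA\cup\{1\})\big)-f(\cS\cA)&=I(\bar X;\bar X+\bar Z\,|\,\bar U)\notag\\
&\le I\big(\bar X;(X_v+Z_v)_v\,\big|\,\bar U\big)=f_U(\cS)-f_{U^*}(\cS).\label{eq:step2}
\end{align}
The inequality $\Phi(U)\le\Phi(U^*)+\eta'$, together with \eqref{eq:step1} and \eqref{eq:step2}, gives \eqref{eq:step}.

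Starting from $\cA=\{1\}$, add the other elements of $\cS^n$ one by one and sum \eqref{eq:step}. The result is $e_{n+1}\le e_1+\lambda e_n+\eta'|\cS|^n$. Therefore
\[
e_N\le(\kappa_0+\eta'|\cS|^N)\sum_{n=0}^{N-1}\lambda^n\le2N(\kappa_0+\eta'|\cS|^N),
\]
and it suffices to take $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dilate}]
Let $D=\chi(s;\bg)$. Let $p\ne0$ be the value at $\bg$ of an integer polynomial of degree at most $D$ with coefficients of modulus at most $2^D$. We show that
\begin{equation}\label{eq:poly}
\Delta(X,pX)\le60(k+2)^2D\kappa .
\end{equation}
This suffices, since $s$ is a quotient $p/p'$ of two such values and $\Delta(X,sX)=\Delta(p'X,pX)\le\Delta(X,p'X)+\Delta(X,pX)$.

Write $p=w_1+\dots+w_T$, where each $w_\ell$ is plus or minus a monomial in $\bg$ of degree at most $D$, and $T\le2^D\binom{D+k}{k}\le2^{2D+k}$. Take
\[
\cS=\{1,1,-1,g_1,\dots,g_k\},\qquad N=5D+2k+2\le4(k+2)D .
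\]
By \eqref{eq:KV} and \eqref{eq:B}, Lemma~\ref{lem:plun} applies with $\kappa_0=3(k+2)\kappa$. Let $U$ be the resulting variable, and write $f=f_U$ and $e=f(\cS^N)-H(X|U)$.

Each signed monomial of degree at most $D$ occurs in $\cS^{D+1}$. Since $1$ occurs twice in $\cS$, it occurs at least $2^{N-D-1}\ge T^2+1$ times in $\cS^N$. Hence $\cS^N$ contains the multiset $\cA$ consisting of $1$ and of $T$ copies of each of $-w_1,\dots,-w_T$. It also contains the multiset $[T+1]$, where $[t]$ denotes $t$ copies of $1$.

Take independent copies $(X_0,U_0)$, $(X',U')$, and $(X_{\ell t},U_{\ell t})$, $1\le\ell,t\le T$, of $(X,U)$. Let $\bar U$ collect all the side information. Put $Y_\ell=\sum_tX_{\ell t}$ and $Y=X_0-\sum_\ell w_\ell Y_\ell$, so that
\[
Y-pX'=X_0-\sum_\ell w_\ell(Y_\ell+X').
\]
Adding independent terms does not decrease entropy, and the variables $Y_\ell+X'$ are conditionally independent given $(X',\bar U)$. Thus
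\begin{align*}
H(X_0-pX'\,|\,U_0,U')&\le H(Y-pX'\,|\,\bar U)=f(\cA)+I(X';Y-pX'\,|\,\bar U)\\
&\le f(\cA)+\sum_{\ell=1}^TI(X';Y_\ell+X'\,|\,\bar U)\\
&=f(\cA)+T\big(f([T+1])-f([T])\big).
\end{align*}
By \eqref{eq:KV}, the increments of $t\mapsto f([t])$ are nonincreasing. The last term is therefore at most $f([T+1])-f([1])\le e$. Also $f(\cA)\le H(X|U)+e$. Removing the conditioning on $U_0,U'$ costs at most $2I(X;U)$, and so
\[
\Delta(X,pX)=H(X_0-pX')-H(X)\le2e+I(X;U)\le5N\kappa_0+2\eta .
\]
Letting $\eta\to0$ gives \eqref{eq:poly}.
\end{proof}

\section{PROOF OF NECESSITY IN THEOREM~\ref{thm:main}}\label{sec:nec}

Suppose that $i\ne j$ and $h_{ij}\ne0$. Under \eqref{eq:E},
\begin{equation}\label{eq:balance}
Ld_j\le A_j-B_j\le H(V_j)\le B_i\le L(1-d_i).
\end{equation}
By Theorem~\ref{thm:formula}, $\cD(\bH)$ is thus contained in the polytope of the familiar two-user bounds,
\[
\cP(\bH):=\big\{d\in[0,1]^K:\ d_i+d_j\le1\text{ whenever }i\ne j\text{ and }h_{ij}\ne0\big\}.
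\]
In particular, $\dsym(\bH)\le1/2$ for nondiagonal $\bH$. This is the lower bound in \eqref{eq:gap} when $\chi=\infty$.

Now let $\bH$ be normalized with $\chi<\infty$. Let $i$ be a looped user attaining the minimum in the definition of $\chi$, and let $C=C(i)$. The existence of a looped user forces $K\ge3$. Fix any $\gamma>1/2-\dsym(\bH)$. Theorem~\ref{thm:formula} provides $V_1,\dots,V_K$ and $L$ with $A_\ell\le L$ and $A_\ell-B_\ell\ge(1/2-\gamma)L$ for all $\ell$. Then $H(V_j)\ge(1/2-\gamma)L$ and $B_\ell\le(1/2+\gamma)L$ for all $j$ and $\ell$.

\textit{Balancing.} If $\Tx_j$ and $\Tx_{j'}$ are distinct neighbors of $\Rx_\ell$, then $H(h_{\ell j}V_j+h_{\ell j'}V_{j'})\le B_\ell$. Hence
\[
\Delta(h_{\ell j}V_j,-h_{\ell j'}V_{j'})\le2\gamma L .
\]
The component $C$ contains at least two transmitters, namely $\Tx_i$ and a neighbor of $\Rx_i$. So every $\Tx_j\in C$ shares a receiver with another transmitter, and the triangle inequality gives $\Delta(V_j,V_j)\le4\gamma L$. Together with \eqref{eq:B}, this yields
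\begin{equation}\label{eq:edge}
\Delta(h_{\ell j}V_j,h_{\ell j'}V_{j'})\le6\gamma L
\end{equation}
for all edges $\Rx_\ell\Tx_j$ and $\Rx_\ell\Tx_{j'}$ of $C$, including the case $j=j'$.

Put $X=V_i$. Applying \eqref{eq:edge} along the spanning tree, whose entries equal $1$, gives $\Delta(X,V_j)\le6K\gamma L$ for all $\Tx_j\in C$. For an arbitrary edge $\Rx_\ell\Tx_j$ of $C$, choose a tree edge $\Rx_\ell\Tx_{j'}$. Then
\[
\Delta(h_{\ell j}X,X)\le\Delta(X,V_j)+\Delta(h_{\ell j}V_j,V_{j'})+\Delta(V_{j'},X)\le(12K+6)\gamma L\le14K\gamma L .
\]

\textit{The direct link.} We can now apply Proposition~\ref{prop:dilate} with $\bg=\bg_C$, $k+2\le K^2$, and $\kappa=14K\gamma L$. It gives
\[
\Delta(X,h_{ii}X)\le1680K^5\chi\gamma L .
\]
Let $\Rx_i\Tx_j$ be a tree edge. By \eqref{eq:KV} and \eqref{eq:B},
\begin{align*}
(1/2-\gamma)L\le A_i-B_i&\le H(h_{ii}V_i+V_j)-H(V_j)\le2\Delta(h_{ii}X,-V_j)\\
&\le6\Delta(h_{ii}X,V_j)\le6\,(1680K^5\chi+6K)\,\gamma L .
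\end{align*}
Hence $1/2\le2^{14}K^5\chi\gamma$. This proves the lower bound in \eqref{eq:gap}, and with it the necessity of \eqref{F}.

\textit{The total number of DoF.} Let $\bH$ be fully connected and $K\ge3$. Let $d\in\cD(\bH)$ satisfy $\sum_id_i=\DoF(\bH)$. By the two-user bounds, any $K-1$ entries of $d$ sum to at most $(K-1)/2$. So every entry is at least $\DoF(\bH)-(K-1)/2$. Since also $\DoF(\bH)\ge K\dsym(\bH)$, we obtain
\[
\frac12-\dsym(\bH)\le\frac K2-\DoF(\bH)\le K\Big(\frac12-\dsym(\bH)\Big),
\]
and \eqref{eq:gapsum} follows from \eqref{eq:gap}.\hfill$\square$

\section{THE INJECTIVITY CONDITION AND THE DOF REGION}\label{sec:cons}

Condition~($*$) of \cite{GSJBS} requires that, for each $i$, the map $(w,w')\mapsto w+h_{ii}w'$ be injective when $w,w'$ range over the values of the polynomials with nonnegative integer coefficients in the off-diagonal entries. Equivalently, no $h_{ii}$ lies in the field generated by the off-diagonal entries.

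\begin{corollary}\label{cor:star}
If $\bH$ is fully connected, or if $K\le4$, then each user achieves $1/2$ DoF if and only if some scaled version of $\bH$ satisfies~($*$). For every $K\ge5$, there is a matrix in which each user achieves $1/2$ DoF although no scaled version satisfies~($*$).
\end{corollary}

\begin{proof}
Let $\F$ be the field generated by the gains of all cycles of $G(\bH)$. We first show that some scaled version satisfies ($*$) if and only if
\begin{equation}\label{eq:global}
h_{ii}/\pi_i\notin\F\quad\text{for every looped user }i.
\end{equation}
Condition \eqref{eq:global} is invariant under scaling. It follows from ($*$), because the off-diagonal entries generate a field containing $\F$ and $\pi_i$. Conversely, assume \eqref{eq:global} and normalize $\bH$, so that the off-diagonal entries generate $\F$. Choose reals $x_C$ algebraically independent over $\Q(\bH)$. Multiply the rows belonging to $C$ by $x_C$ and the columns belonging to $C$ by $1/x_C$. This changes only the direct gains of users that are not looped, and makes them transcendental over $\F$. So ($*$) holds.

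If $\bH$ is fully connected and $K\ge3$, then $G(\bH)$ is connected, and \eqref{eq:global} coincides with \eqref{F}. Next let $K\le4$, and let user $i$ be looped. A path from $\Rx_i$ to $\Tx_i$ begins with $\Rx_i,\Tx_j,\Rx_\ell$, where $i,j,\ell$ are distinct. A cycle outside $C(i)$ would require $K=4$ and would be a $4$-cycle through the two remaining receivers and the two remaining transmitters. It would then contain the edge $\Rx_m\Tx_m$ for the fourth user $m$, which is impossible. Thus $\F=\F_{C(i)}$, and the two conditions again coincide.

Finally, consider
\[
\bH=\begin{pmatrix}\sqrt2&1&0&0&0\\0&1&1&0&1\\1&1&1&0&0\\0&0&1&1&\sqrt2\\0&0&0&0&1\end{pmatrix}.
\]
The components of $G(\bH)$ are the path $\Rx_1\Tx_2\Rx_3\Tx_1$, the cycle $\Rx_2\Tx_3\Rx_4\Tx_5$, and two isolated vertices. Only user $1$ is looped, with $h_{11}/\pi_1=\sqrt2$ and $\F_{C(1)}=\Q$, whereas $\F=\Q(\sqrt2)$. So \eqref{F} holds and \eqref{eq:global} fails. For $K>5$, add users without cross links.
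\end{proof}

Theorem~\ref{thm:main} also decides, for every topology, when the two-user bounds are tight for the total number of DoF or any other weighted sum. One applies the next result to the face of $\cP(\bH)$ on which the sum is maximal.

\begin{corollary}
Let $\mathcal F$ be a nonempty face of $\cP(\bH)$, and let $\mathcal I$ be the set of users $i$ with $d_i=1/2$ throughout $\mathcal F$. Then $\mathcal F$ meets $\cD(\bH)$ if and only if the principal submatrix $\bH_{\mathcal I}$ satisfies \eqref{F}. In particular, $\cD(\bH)=\cP(\bH)$ if and only if $\bH$ satisfies \eqref{F}.
\end{corollary}

\begin{proof}
We may regard \eqref{F} as vacuous for fewer than two users. Deleting users does not increase $A_i$, and by \eqref{eq:KV} does not decrease $A_i-B_i$, for the remaining users. So if $\mathcal F$ meets $\cD(\bH)$, each user of $\bH_{\mathcal I}$ achieves $1/2$ DoF, and \eqref{F} holds for $\bH_{\mathcal I}$.

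For the converse we use the standard half-integrality of $\cP(\bH)$ \cite{NT74}. Choose $d^\circ\in\mathcal F$ with $d_i^\circ\ne1/2$ for all $i\notin\mathcal I$. Obtain $d$ by rounding entries above $1/2$ to $1$ and entries below $1/2$ to $0$. Then $d\in\cP(\bH)$, and every constraint that is tight at $d^\circ$ is tight at $d$. Hence $d\in\mathcal F$. Silence the users with $d_i=0$. Those with $d_i=1$ then have no cross link to or from an active user, and those in $\mathcal I$ achieve $1/2$ DoF by Theorem~\ref{thm:main}. So $d\in\cD(\bH)$.

If $\bH$ satisfies \eqref{F}, so do its principal submatrices. Then the convex set $\cD(\bH)$ contains every vertex of $\cP(\bH)$. Conversely, $\cP(\bH)$ contains $(1/2,\dots,1/2)$.
\end{proof}

\section{AN APPLICATION}\label{sec:app}

Let $\mathcal R=\{0,1,\infty,g_1,\dots,g_k\}$ with distinct $g_1,\dots,g_k\in\Q\setminus\{0,1\}$, and let $s\in\Q\setminus\mathcal R$. The \emph{sum-difference exponent} $\SD(\mathcal R;s)$, which arises in the arithmetic approach to the Kakeya problem, is the least constant such that
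\[
H(X+sY)\le\SD(\mathcal R;s)\max_{a\in\mathcal R}H(X+aY)
\]
for all discrete rational $X,Y$, not necessarily independent. Here $X+\infty Y:=Y$. With $D=\chi(s;\bg)$, Tao \cite{Tao25} proved
\[
\frac{c_k}{D^{k+1}}\le2-\SD(\mathcal R;s)\le\frac{C_k\log(2+D)}{D}.
\]
He showed that the true order is $1/D$ for $k=0$, and tentatively conjectured the same for all $k$.

\begin{theorem}
For all $k\ge0$,
\[
\frac1{1500(k+2)^3D}\le2-\SD(\mathcal R;s)\le\frac{6(k+2)^2}{D}.
\]
\end{theorem}

\begin{proof}
\textit{Upper bound.} We may assume $D>2(k+2)$, as the bound is trivial otherwise. Let $n$ be the largest integer with $2n(k+2)<D$, so that $n\ge D/(4(k+2))$. Apply Lemma~\ref{lem:growth} with $b=2$, and let $X,Y$ be independent and uniform on $\cW$. Then $H(X+sY)=2\log|\cW|$, while $H(X+aY)\le\log|\cW^+|$ for $a\in\mathcal R$. Thus $\SD(\mathcal R;s)\ge2\cdot2^{-(k+1)/n}\ge2-6(k+2)^2/D$.

\textit{Lower bound.} The reduction to independent variables is due to Tao \cite[Sec.~3]{Tao25}. We include a short Balog--Szemer\'edi--Gowers argument for it, in the style of \cite{Tao10}. We use submodularity in the following form: if $J$ is a function of $E$ and also a function of $E'$, then
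\begin{equation}\label{eq:submod}
H(E,E')+H(J)\le H(E)+H(E').
\end{equation}

Let $M=\max_{a\in\mathcal R}H(X+aY)>0$ and $H(X+sY)=(2-\gamma)M$. Then $H(X,Y)\ge(2-\gamma)M$. So $H(X|Y)$ and $H(Y|X)$ are at least $(1-\gamma)M$, and $I(X;Y)\le\gamma M$. Form a Markov chain $\tilde X,Y',X,Y,X',\tilde Y$ in which every two neighbors have the joint distribution of $X$ and $Y$. Its entropy is at least $(6-5\gamma)M$.

Let $a\in\{1,g_1,\dots,g_k\}$. Apply \eqref{eq:submod} with
\[
E=(\tilde X+aY',\,X+aY',\,X+aY,\,X'+aY,\,X'+a\tilde Y),\qquad E'=(\tilde X,\tilde Y),
\]
and $J=\tilde X+a\tilde Y$, the alternating sum of the entries of $E$. The pair $(E,E')$ determines the chain, so
\begin{equation}\label{eq:bsg1}
H(\tilde X+a\tilde Y)\le(1+5\gamma)M .
\end{equation}
With $E=(\tilde X+Y',X+Y')$ and $E'=(\tilde X,X)$, we get $H(X-\tilde X)\le(1+2\gamma)M$ in the same way. By symmetry, $H(Y-\tilde Y)\le(1+2\gamma)M$.

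Given $U=(X',Y')$, the variables $\tilde X$, $\tilde Y$, and $(X,Y)$ are independent. Both $H(\tilde X|U)$ and $H(\tilde Y|U)$ lie in $[(1-\gamma)M,M]$. Apply \eqref{eq:submod} conditionally on $U$, with $E=(X-\tilde X,Y-\tilde Y,\tilde X+s\tilde Y)$, $E'=(X,Y)$, and $J=X+sY$. This gives
\[
H(X+sY|U)\le H(\tilde X+s\tilde Y|U)+6\gamma M .
\]
Since $I(X,Y;U)\le2I(X;Y)\le2\gamma M$, we conclude that
\begin{equation}\label{eq:bsg2}
H(\tilde X+s\tilde Y|U)\ge(2-9\gamma)M .
\end{equation}

Let $X_u,Y_u$ have the distributions of $\tilde X,\tilde Y$ given $U=u$, and set
\[
\kappa_u:=\sum_{a\in\{1,g_1,\dots,g_k\}}\Delta(X_u,-aY_u).
\]
By \eqref{eq:bsg1}, the mean of $\kappa_u$ is at most $6(k+1)\gamma M$. For each $a$ in the sum, $\Delta(X_u,aX_u)\le\Delta(X_u,-aY_u)+\Delta(X_u,-Y_u)\le2\kappa_u$. Proposition~\ref{prop:dilate} therefore yields
\[
\Delta(X_u,-sY_u)\le\Delta(X_u,sX_u)+\Delta(X_u,-Y_u)\le241(k+2)^2D\kappa_u .
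\]
By \eqref{eq:bsg2}, the mean of the left-hand side is at least $(1-9\gamma)M$. Hence $1-9\gamma\le1446(k+2)^3D\gamma$, which implies the claim.
\end{proof}

\section*{Appendices}

\subsection*{A. Quantized entropy}

Let $U,U'$ be discrete random vectors in $\R^n$, let $Z$ be an independent vector of $n$ noise samples, and let $0<\delta\le1$. With $c$ depending only on the noise distribution and $c_a$ only on $a$,
\begin{align}
|I(U;U/\delta+Z)-H_\delta(U)|&\le cn,\label{eq:A1}\\
|H_\delta(U)-H_\delta(U')|&\le c_an&&\text{if }\|U-U'\|_\infty\le a\delta,\label{eq:A2}\\
H_\delta(U)&\le n\log(1/\delta)+c_an&&\text{if }\|U\|^2\le an.\label{eq:A3}
\end{align}
To prove \eqref{eq:A1}, put $Y=U/\delta+Z$ and note that $\lfloor Y\rfloor-\lfloor U/\delta\rfloor-\lfloor Z\rfloor\in\{0,1\}^n$. Hence
\begin{align*}
I(U;Y)&=h(Y)-h(Z)\le H(\lfloor Y\rfloor)-h(Z)\le H_\delta(U)+H(\lfloor Z\rfloor)+n-h(Z),\\
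I(U;Y)&\ge H_\delta(U)-H\big(\lfloor U/\delta\rfloor\,\big|\,\lfloor Y\rfloor\big)\ge H_\delta(U)-H(\lfloor Z\rfloor)-n .
\end{align*}
For \eqref{eq:A2}, each entry of $\lfloor U/\delta\rfloor-\lfloor U'/\delta\rfloor$ takes at most $2a+3$ values. For \eqref{eq:A3}, add to $\lfloor U/\delta\rfloor$ an independent vector uniform on $[0,1)^n$. The sum has differential entropy $H_\delta(U)$ and norm at most $\sqrt n(\sqrt a+1)/\delta$, so the Gaussian maximum-entropy bound applies.

\subsection*{B. Entropy sumset inequalities}

The Ruzsa distance is nonnegative and symmetric, and $\Delta(aX,aY)=\Delta(X,Y)$ for $a\ne0$. For discrete real $X,Y,Z$, we have (see \cite{Tao10} and \cite[App.~A]{GGMT25})
\begin{equation}\label{eq:B}
\begin{gathered}
\Delta(X,Z)\le\Delta(X,Y)+\Delta(Y,Z),\\
\Delta(X,-Y)\le3\Delta(X,Y),\qquad|H(X)-H(Y)|\le2\Delta(X,Y).
\end{gathered}
\end{equation}
For independent $X,Y,Z$, the Kaimanovich--Vershik inequality states that
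\begin{equation}\label{eq:KV}
H(X+Y+Z)-H(Y+Z)\le H(X+Y)-H(Y).
\end{equation}
This is the data-processing inequality $I(X;X+Y+Z)\le I(X;X+Y)$. By averaging, it also holds conditionally on side information given which $X,Y,Z$ are independent.

\end{document}
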